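# Prefundamental representations and completeness of the Bethe Ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** The prefundamental modules over the Borel subalgebra of a quantum loop algebra give rise to the Baxter operators of the associated XXZ model. We determine the eigenvalues of these operators in all affine types, for $q$ not a root of unity and any non-resonant twist. They are the polynomial solutions of a full $Q\widetilde Q$-system attached to a simply-laced group. For a chain of fundamental modules with generic or equal inhomogeneities, each weight space is the regular representation of the coordinate ring of the scheme of solutions, and the eigenlines are in bijection with the solutions.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with set of nodes $I$, and let $q\in\mathbb C^\times$ be of infinite order. A finite-dimensional module over the quantum loop algebra $U_q(\mathscr L\mathfrak g)$ is the state space of a quantum integrable model. Its Hamiltonians are commuting transfer matrices, which depend on a character $Z$ of the weight lattice, called the twist.

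Extending [BLZ], Hernandez and Jimbo [HJ] constructed the prefundamental modules $L^\pm_{i,a}$ over the Borel subalgebra. Frenkel and Hernandez [FH15] used them to express every eigenvalue of the transfer matrices through polynomials $Q_i(z)$, the eigenvalues of the Baxter operators. These satisfy the $Q\widetilde Q$-system and, in non-degenerate cases, the Bethe equations [FH18, FJMM]. The twisted prefundamental modules and their $Q\widetilde Q$-system are due to Wang [W]. At (co)minuscule nodes, the modules were realized on unipotent quantum coordinate rings in [JKP23, JKP25] and, for twisted types, by Jang [J].

These results give necessary conditions on an eigenvalue. The *completeness problem* asks for equations whose solutions are exactly the eigenvalues. The Bethe equations do not suffice, since they have singular and spurious solutions. Completeness was proved for $\mathfrak{sl}_2$ with generic parameters in [TV], and for rational chains of type $A$ by means of Wronskians in [MTV, CLV]. For Gaudin models it is known in all types [FFR, Ry]. For spin chains of other types, the spectrum is expected to be described by extended $Q$-systems [FFK, ESV, EV, FH24] or by $q$-opers [FKSZ]. To our knowledge this has not been proved outside type $A$.

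In this paper we prove it in all affine types. Let $L(P)$ be the simple module attached to a tuple of polynomials $P=(P_i)$, with highest weight $\lambda$. Let $L(P)_{\mathbf n}$ be its subspace of weight $\lambda-\sum n_i\alpha_i$. We call $Z$ *non-resonant* if $Z^\alpha\notin q^{\mathbb Z}$ for every root $\alpha$.

To a tuple $Q=(Q_i)$ we attach vector-valued power series in the fundamental representations of a simply-laced group $\mathsf G$. Their first two coordinates are $Q_i$ and $\widetilde Q_i$. We call $Q$ a *solution* if all these vectors are polynomial, and a *primitive* solution if moreover they vanish nowhere (Definition 4.1). The solutions of degree $\mathbf n$ form a scheme $\mathrm{QQ}_{\mathbf n}(P)$.

**Theorem 1.1** (Theorems 4.5, 5.4, 5.6). *Let $Z$ be non-resonant, and let $L(P)$ be a finite-dimensional simple module over an untwisted or twisted quantum loop algebra.*

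1. *Every joint eigenvalue of the Baxter operators on $L(P)_{\mathbf n}$ is a point of $\mathrm{QQ}_{\mathbf n}(P)$.*
2. *Every primitive point of $\mathrm{QQ}_{\mathbf n}(P)$ is such an eigenvalue. Its generalized eigenspace is free of rank one over the local ring of the point, and its eigenspace is a line.*

We obtain the following consequences (Corollary 5.5).

- (a) For any $P$, the solutions are exactly the eigenvalues on the modules $L(P')$ with $P'$ below $P$ in the dominance order.
- (b) For a tensor product of fundamental modules with generic or equal spectral parameters, the algebra of transfer matrices on a weight space is the coordinate ring of $\mathrm{QQ}_{\mathbf n}(P)$. This includes all homogeneous fundamental chains.
- (c) In untwisted types, for generic spectral parameters and $\deg P_i\ge 2n_i$, the ordinary Bethe equations have exactly $\dim L(P)_{\mathbf n}$ admissible solutions.

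The proof does not construct Bethe vectors. We add auxiliary tensor factors, recorded by polynomials $B_i$. The Bethe equations are linear in the $B_i$, so their admissible solutions form an irreducible variety. A single admissible eigenvalue then forces this whole variety into the spectrum. A local action of $\mathsf G$ shows that every primitive solution is a smooth point of its closure. Finally we send the auxiliary factors to infinity.

Several ingredients come from earlier work. The action of $\mathsf G$ is a local form of the reproduction procedure of [MV]. In simply-laced types, our frames are the Miura $q$-opers of [FKSZ], and they are close to the bands of [FL] and the varieties of [KLLPW]. Formulas like Proposition 3.3 appear in that circle of ideas; see also [ESV, Ze] and, for other types, [GHL]. The unfolded diagram is that of [FO, VV]. Lemma 2.1 is modelled on the polynomiality arguments of [FJMM, HZ].

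Section 2 recalls transfer matrices and bounds their poles. Section 3 introduces frames. In Section 4 we define the full $Q\widetilde Q$-system and prove Theorem 1.1(1). Section 5 contains the converse and the twisted types.

## 2. Quantum loop algebras and transfer matrices

Until Section 5.4 the algebra is untwisted. Modules are finite-dimensional of type 1, and our conventions are those of [FH15].

### 2.1. $q$-characters

Let $(c_{ij})$ be the Cartan matrix and $(d_i)$ the minimal positive integers such that $(\alpha_i,\alpha_j)=d_ic_{ij}$ is symmetric. Put $q_i=q^{d_i}$, $r=\max d_i$ and $\ell=rh^\vee$, and define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$. Fix a logarithm of $q$. The quantum Cartan matrix $C(x)$ has entries $x^{d_i}+x^{-d_i}$ on the diagonal and $[c_{ij}]_x$ elsewhere. Its inverse is $\widetilde C(x)$.

A *tuple* is a family $F=(F_i(z))_{i\in I}$ of power series with constant term $1$. Set
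$$E_i[F](z)=\prod_{j\ne i}\prod_{k=1}^{-c_{ij}}F_j(zq^{c_{ij}+2k-1}),\qquad \Lambda_i[F](z)=\frac{F_i(zq_i)F_i(zq_i^{-1})}{E_i[F](z)} .$$
Since $C(q^k)$ is invertible for $k\geq1$, the map $F\mapsto\Lambda[F]$ is a bijection on tuples.

For a tuple $P$ of polynomials, $L(P)$ is the simple module with highest monomial $\prod Y_{i,a}$, where $a$ runs over the roots of $P_i$. We define the tuple $f=f^P$ by $\Lambda_i[f]=1/P_i$.

We write $Y_{i,a}=\Psi_{i,aq_i^{-1}}/\Psi_{i,aq_i}$, where $\Psi_{i,a}$ stands for the highest $\ell$-weight of $L^+_{i,a}$. The simple root monomials are $A_{i,a}$. We use the following facts.

**(Q1)** [FR, FM] The Grothendieck ring is a polynomial ring in the fundamental modules. The $q$-character $\chi_q$ identifies it with the common kernel of the screening operators. An element of this kernel is determined by its dominant monomials.

**(Q2)** [FM] Each monomial of $L(P)$ is the highest one times a product of $A_{i,a}^{-1}$. The lowest monomial is obtained from the highest by $Y_{i,a}\mapsto Y^{-1}_{i^*,aq^\ell}$.

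**(Q3)** [Na, H06] A Kirillov–Reshetikhin module has only one dominant monomial.

We write $W^j_{k,a}$ for the Kirillov–Reshetikhin module with lowest monomial $\Psi_{j,a}/\Psi_{j,aq_j^{-2k}}$.

Write $P'\preceq P$ if $P'=P/\Lambda[G]$ for a tuple $G$ of polynomials. This is the usual order on dominant monomials. If $P$ is minimal, then $L(P)$ is a tensor product of fundamental modules, by (Q2).

In a nontrivial product of $A_{i,a}$ over one $q^{\mathbb Z}$-orbit, the variables with the leftmost and the rightmost parameters do not cancel. Hence $P$ is minimal whenever no ratio of two roots of $\prod_iP_i$ lies in $q^{\mathbb Z}\setminus\{1\}$.

### 2.2. $R$-matrices

Let $\mathcal R_{W,V}(z)\in\operatorname{End}(W\otimes V)[[z]]$ be the universal $R$-matrix on $W(z)\otimes V$, where $W(z)$ is the spectral shift of $W$. The next statements are taken from [Da98, FR, Ka] and [FH15, §5].

**(R1)** Let $W,V$ be simple. Then $W(z)\otimes V$ is simple for generic $z$. After division by its eigenvalue on the product of the highest weight vectors, $\mathcal R_{W,V}(z)$ is rational and regular at $0$ and $\infty$. Its composition with the flip is an intertwiner. The operator $\mathcal R_{W,V}(0)$ is $q^{-(\mathrm{wt},\mathrm{wt})}$ plus terms lowering the weight of $V$.

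**(R2)** With $U_\gamma$ denoting the weight spaces of the algebra,
$$\Delta(x^-_{i,k})\in1\otimes x^-_{i,k}+\sum_{\gamma\ge0}U_{-\alpha_i-\gamma}\otimes U_\gamma .$$

**(R3)** There are commuting Cartan series $\mathsf T_i(z)$ such that
$$\mathsf T_i(z)^{\mp1}x^\pm_{j,k}=(x^\pm_{j,k}-\delta_{ij}z\,x^\pm_{j,k-1})\,\mathsf T_i(z)^{\mp1}.$$
The eigenvalue of $\mathsf T_i(z)$ on the highest monomial of $L(P)$ is $f_i(z)$, and each factor $A^{-1}_{j,a}$ multiplies it by $(1-z/a)^{\delta_{ij}}$. Moreover
$$\mathcal R=\mathcal R^+\mathcal R^0\mathcal R^-q^{-(\mathrm{wt},\mathrm{wt})},\qquad \mathcal R^\pm\in1+\textstyle\sum_{\gamma>0}U_{\pm\gamma}\otimes U_{\mp\gamma}.$$
On a joint Cartan eigenvector of $W$, the factor $\mathcal R^0$ is given by the monomial of that vector with $\Psi_{i,a}$ replaced by $\mathsf T_i(az)$.

**Lemma 2.1.** *Let $V=L(P)$, $W=W^j_{k,a}$ and $a'=aq_j^{-2k}$. Then*
$$L(z)=\mathcal R_{W,V}(z)\big/\big(f_j(az)\,f_{j^*}(a'q^{-\ell}z)\big)$$
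*is a polynomial. Its degree is bounded by a number $D$ which depends only on the degrees of the $P_i$.*

*Proof.* By (Q2), $\mathsf T_j(z)$ acts on the lowest weight vector of $V$ by $f^-_j(z)=1/f_{j^*}(q^{-\ell}z)$. The module $V$ is generated from its highest vector by the $x^-_{i,k}$, and from its lowest vector by the $x^+_{i,k}$. Hence (R3) shows that $\mathsf T_j/f_j$ and $f_j^-/\mathsf T_j$ are polynomial on $V$.

Let $w\in W$ be a lowest weight vector. Up to a constant weight factor, the diagonal block of $L(z)$ on $w\otimes V$ is
$$\frac{\mathsf T_j(az)}{f_j(az)}\cdot\frac{f^-_j(a'z)}{\mathsf T_j(a'z)}. \tag{2.1}$$
This is a nonzero polynomial, so $L(z)$ is rational by (R1).

Suppose that $L(z)$ has a pole at $z_0\ne0$. Its leading coefficient gives a nonzero homomorphism $\phi:W(z_0)\otimes V\to V\otimes W(z_0)$ whose block from $w\otimes V$ to $V\otimes w$ vanishes. The subspace $w\otimes V$ generates the source, and by (R2) it is stable under all $x^-_{i,k}$. So its image is nonzero and stable under them.

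Among all nonzero components in $V\otimes W_\nu$ of elements of this image, choose one with $\nu$ of minimal height. Then $\nu$ is not the lowest weight. As $W$ is simple, some $1\otimes x^-_{i,k}$ does not kill this component. By (R2), applying $x^-_{i,k}$ produces a component of smaller height, a contradiction.

Thus $L(z)$ is a polynomial. By (R1), its degree is that of its eigenvalue on the highest weight vectors. This eigenvalue is a constant times $f_j^-(az)/f_j(az)$, whose degree is the coefficient of $\alpha_j$ in $\lambda-w_0\lambda$. ∎

### 2.3. Transfer matrices

On a weight space $V_\mu$ put $T_W(z)=\operatorname{Tr}_W(u\,\mathcal R_{W,V}(z))$, where $u$ acts on $W_\nu$ by $Z^\nu q^{(\nu,\mu)}$. The factor $q^{(\nu,\mu)}$ only reparametrizes the twist, and it preserves non-resonance.

The coefficients of all $T_W(z)$ generate a commutative subalgebra of $\operatorname{End}V_\mu$, the *Bethe algebra*. By [FR], $[W]\mapsto T_W(z)$ is a ring homomorphism with
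$$T_{W(a)}(z)=T_W(az),\qquad T_W(0)=\textstyle\sum_\nu Z^\nu\dim W_\nu .$$

## 3. Frames and Kirillov–Reshetikhin modules

### 3.1. The unfolded diagram

Put $d_{ij}=\min(d_i,d_j)$. Choose $\epsilon_i\in\mathbb Z/2$ with $\epsilon_i-\epsilon_j\equiv d_{ij}$ whenever $c_{ij}<0$.

A *vertex* is a pair $s=(i,p)$ with $p\equiv\epsilon_i \pmod 2$. Its *position* is $p$ and its *color* is $(i,\,p\bmod 2d_i)$. The colors of $(i,p)$ and $(j,p')$ are adjacent if $c_{ij}<0$ and $p-p'\equiv d_{ij}\pmod{2d_{ij}}$. The colors form a simply-laced Dynkin diagram:

| $\mathfrak g$ | $A,D,E$ | $B_n$ | $C_n$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|
| colors | same type | $A_{2n-1}$ | $D_{n+1}$ | $E_6$ | $D_4$ |

Vertices with the same position have distinct, non-adjacent colors.

A *chamber* is a pair $\kappa=(i,p)$ such that $(i,p\pm d_i)$ are vertices. We view it as the interval $(p-d_i,p+d_i)$, with the color of its endpoints. A *cut* is an element $t\in\mathbb Z+\frac12$. Each cut lies in one chamber of each color.

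A vertex $s=(i,p)$ separates the chambers $s^\pm=(i,p\pm d_i)$. The chambers of adjacent colors which contain $p$ are the $(j,p+c_{ij}+2k-1)$ with $j\neq i$ and $1\le k\le-c_{ij}$. For a family $(F_\kappa)$, let $E_s[F]$ be the product over these chambers, and put $\Lambda_s[F]=F_{s^-}F_{s^+}/E_s[F]$. Writing $\Psi_{(i,p)}=\Psi_{i,q^p}$, we have
$$A_{i,q^p}=\Lambda_{(i,p-d_i)}[\Psi]\big/\Lambda_{(i,p+d_i)}[\Psi]. \tag{3.1}$$

Let $\mathsf G$ be the simply connected group of the diagram of colors. We use the following notation.

- $\varphi_\imath:SL_2\to\mathsf G$ is a pinning, with Chevalley generators $\mathsf e_\imath,\mathsf f_\imath$ and maximal torus $\mathsf H$.
- $\mathsf U^\pm$ are the maximal unipotent subgroups, and $\mathsf B=\mathsf U^-\mathsf H$.
- $\mathsf V_\imath$ is the fundamental representation with highest vector $v_\imath$. The coefficient of $v_\imath$ is the *top coordinate*.
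- $\dot w_0$ is the lift of the longest element built from the $\varphi_\imath\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
- $\mathsf V_{\imath^*}$ is the dual of $\mathsf V_\imath$, with invariant pairing normalized by $\langle v_{\imath^*},\dot w_0v_\imath\rangle=1$.

### 3.2. Frames

**Definition 3.1.** Let $K$ be a commutative $\mathbb C$-algebra. A *frame* with *sources* $P_s\in K$ is a sequence $b_t\in\mathsf B(K)$, indexed by an interval of cuts, such that for some $Y_s\in K^\times$
$$b_{p-1/2}^{-1}\,b_{p+1/2}=\prod_s\varphi_{\imath(s)}\begin{pmatrix}Y_s^{-1}&0\\P_s&Y_s\end{pmatrix}. \tag{3.2}$$
Here $s$ runs over the vertices at position $p$, and $\imath(s)$ is the color of $s$.

For a chamber $\kappa$ of color $\imath$, the vector $\mathbf Q_\kappa=b_tv_\imath$ does not depend on $t\in\kappa$. Let $Q_\kappa$ and $\widetilde Q_\kappa$ be its coefficients of $v_\imath$ and $\mathsf f_\imath v_\imath$. Then $Y_s=Q_{s^-}/Q_{s^+}$.

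Write $b_t=n_th_t$ with $n_t\in\mathsf U^-$ and $h_t\in\mathsf H$. Then (3.2) becomes the Chamber Ansatz of [BZ]:
$$n_{p-1/2}^{-1}\,n_{p+1/2}=\prod_s\exp(X_s\mathsf f_{\imath(s)}),\qquad X_s=P_s/\Lambda_s[Q]. \tag{3.3}$$
In particular, $Q_{s^-}\widetilde Q_{s^+}-Q_{s^+}\widetilde Q_{s^-}=P_sE_s[Q]$. If $\kappa$ has left endpoint $s$ and right endpoint $u$, it follows that
$$Q_{u^+}P_sE_s[Q]+Q_{s^-}P_uE_u[Q]=Q_\kappa\,(Q_{s^-}\widetilde Q_{u^+}-Q_{u^+}\widetilde Q_{s^-}). \tag{3.4}$$

We record three elementary properties.

**(F1)** The sources, the units $Q_\kappa$ and one element $n_t$ may be chosen freely, and they determine the frame.

**(F2)** For units $c_\kappa$, the vectors $c_\kappa\mathbf Q_\kappa$ come from a frame with sources $P_s\Lambda_s[c]$.

**(F3)** Let $K'\subset K$ be a subalgebra. If all $b\,v_\imath$ are defined over $K'$ and their top coordinates are units of $K'$, then $b\in\mathsf B(K')$. Indeed, the $\mathsf U^-$-orbit of $(v_\imath)_\imath$ is closed and free.

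**Lemma 3.2.** *Let $g\in\mathsf G(K)$, and suppose that the top coordinates of all $g\mathbf Q_\kappa$ are units. Then the vectors $g\mathbf Q_\kappa$ come from a frame with the same sources.*

*Proof.* The hypothesis means that $gb_t=b'_tu_t$ with $b'_t\in\mathsf B$ and $u_t\in\mathsf U^+$. Let $M$ be the element (3.2), and put $\mathsf L=\prod_s\varphi_{\imath(s)}(SL_2)$. Then $(b'_{p-1/2})^{-1}b'_{p+1/2}$ lies in $\mathsf U^+M\mathsf U^+\cap\mathsf B$, which is contained in $\mathsf L\cap\mathsf B$. On $\mathsf U^+\mathsf L\mathsf U^+$, the lower left entries of the $\mathsf L$-component are invariant under multiplication by $\mathsf U^+$ on either side. ∎

### 3.3. A formula for $q$-characters

**Proposition 3.3.** *Let $\kappa=(j,p)$ be a chamber of color $\jmath$, and put $\kappa_k=(j^*,p-\ell-2kd_j)$. Then $\kappa_k$ is a chamber of color $\jmath^*$. For a frame with all sources equal to $1$,*
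$$\langle\mathbf Q_{\kappa_k},\mathbf Q_\kappa\rangle=\chi_q(W^j_{k,q^p})\quad(k\ge0),\qquad\langle\mathbf Q_{\kappa_{-1}},\mathbf Q_\kappa\rangle=0,$$
*where $Y_{i,q^u}$ is evaluated at $Y_{(i,u)}$.*

*Proof.* Let $t=p+\frac12$ and $t'\le t$. Put $\tau=\langle b_{t'}v_{\jmath^*},b_tv_\jmath\rangle$. This is the coefficient of $\dot w_0v_\jmath$ in $b_{t'}^{-1}b_tv_\jmath$, hence a universal Laurent polynomial in the $Y_s$. We may assume $Q=\Psi$.

*Step 1: $\tau$ lies in the image of $\chi_q$.* Apply Lemma 3.2 with $g=1+\varepsilon\mathsf e_\imath$ and $\varepsilon^2=0$. This preserves $\tau$. By (3.3), it multiplies $Y_s$ by $1-\varepsilon X_s$ if $s$ has color $\imath$, and fixes the other $Y_s$. Hence
$$\sum_{\imath(s)=\imath}X_sY_s\,\partial\tau/\partial Y_s=0 .$$
By (3.1), $X_{(i,u+d_i)}=A_{i,q^u}X_{(i,u-d_i)}$. So these are the screening equations, and (Q1) applies.

*Step 2: $\tau$ has at most one dominant monomial.* Apply the factors (3.2) to $v_\jmath$ from right to left. On a vector of $\imath(s)$-weight $g_s$, the factor at $s$ acts by $\sum_{a\geq0}Y_s^{a-g_s}\mathsf f_{\imath(s)}^{a}/a!$. So a sequence of exponents $(a_s)$ contributes a multiple of $\prod Y_s^{a_s-g_s}$.

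Dominance requires $a_s\ge g_s$. On an extremal vector, non-vanishing requires $a_s\le\max(g_s,0)$. By induction, only the *greedy* sequence $a_s=\max(g_s,0)$ can contribute a dominant monomial. It does so, with coefficient $1$, exactly when it reaches the lowest weight between $t$ and $t'$.

*Step 3: the greedy sequence.* Let $a_s\ge0$ be the number of factors $A^{-1}_{j,q^p}$ in the lowest monomial of the fundamental module with highest monomial $Y_s$. By (Q2),
$$\sum_u a_{(i,p-u)}x^u=\widetilde C_{ji}(x)+x^\ell\widetilde C_{j^*i}(x).$$
Only vertices occur, by parity. Only $0<u<\ell$ occur, since $\widetilde C$ vanishes at $0$ and $\infty$. Multiplying by $C(x)$ gives $\prod_s\Lambda_s[\Psi]^{a_s}=\Psi_\kappa\Psi_{\kappa_0}$.

Let $\nu$ be the final weight for this sequence. For $t'\ll0$, comparison of (3.2) with (3.3) gives
$$\nu(h_{t'})\prod_{t'<s<t}Y_s^{a_s-g_s}=\Psi_\kappa\prod_s\Lambda_s[\Psi]^{-a_s}=\Psi_{\kappa_0}^{-1}.$$
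These $Y_s$, together with the variables $\Psi$ of the chambers containing $t'$, are multiplicatively independent. So $-\nu$ is the fundamental weight of the color of $\kappa_0$. Moreover $a_s-g_s=1$ for the vertices of that color to the left of $\kappa_0$, where $a_s=0$, and $a_s=g_s$ for all other vertices. Hence $(a_s)$ is greedy, $\nu$ is the lowest weight, and $\kappa_0$ has color $\jmath^*$.

For $k\ge0$, take $t'\in\kappa_k$ with $t'<p-\ell$. The dominant monomial is $\Psi_{\kappa_k}/\Psi_{\kappa_0}$, and (Q3) gives the first formula. At the right endpoint $s$ of $\kappa_0$ we have $g_s=a_s\ge0$, so the lowest weight has not yet been reached. Thus $\tau=0$ for $t'\in\kappa_{-1}$. ∎

**Example 3.4.** In type $B_2$ we have $\mathsf G=SL_4$ and $\ell=6$. Let $j$ be the long node and $k=1$. The three lowering operators of $\mathbb C^4$ are applied at distances $u_1<u_2<u_3$ from $p$, with $u_1\in\{2,6\}$, $u_2$ odd and $u_3\in\{4,8\}$. The five choices give the five monomials of the vector representation.

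**Corollary 3.5.** *Consider two frames, indexed by all cuts, with sources $1$. Suppose that all fundamental $q$-characters take the same values on both. Then there is a unique $g\in\mathsf G(K)$ with $\mathbf Q'_\kappa=g\mathbf Q_\kappa$ for all $\kappa$.*

*Proof.* The case $k=0$ of Proposition 3.3 shows that $b_{t-\ell}^{-1}b_t\in\mathsf U^+\dot w_0\mathsf U^+$. So there is a unique $g_t\in b_t\mathsf U^+\cap b_{t-\ell}\mathsf U^+\dot w_0$. For $\kappa\ni t$ of color $\jmath$, it sends $v_\jmath$ to $\mathbf Q_\kappa$ and $\dot w_0^{-1}v_{\jmath^*}$ to $\mathbf Q_{\kappa_0}$, and these conditions determine it.

The element $g_{p-1/2}^{-1}g_{p+1/2}$ fixes $v_\jmath$ and $\dot w_0^{-1}v_{\jmath^*}$ for every color $\jmath$ not occurring at position $p$. Hence it lies in $\prod_s\varphi_{\imath(s)}(SL_2)$. The diagonal entries of each factor are the pairings of Proposition 3.3 with $k=1$ and $k=-1$. The lower left entry is $1$, as in Lemma 3.2. So each factor is $\left(\begin{smallmatrix}\chi&-1\\1&0\end{smallmatrix}\right)$, with $\chi$ a fundamental $q$-character. Therefore $g=g'_tg_t^{-1}$ does not depend on $t$. ∎

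## 4. The full $Q\widetilde Q$-system and Baxter operators

From now on $Z$ is non-resonant, unless it is explicitly allowed to vary.

### 4.1. Periodic frames

Choose $\zeta_i$ with $\zeta_i^{2d_i}=Z^{\varpi_i}$. Let $\zeta\in\mathsf H$ act on $v_\imath$ by $\zeta_i$ for each color $\imath$ over $i$.

The shift $p\mapsto p+2$ induces a pinned automorphism $\varrho$ of $\mathsf G$ of order $r$. It acts trivially on every root space that it fixes. The sums of the $\varrho$-orbits of roots form the root system of $\mathfrak g$, and the value of $\zeta^2$ on such a sum $\alpha$ is $Z^\alpha$. Put
$$\Theta(g)(z)=\zeta^{-2}\varrho(g(q^2z))\,\zeta^2 .$$
With $\mathsf h,\mathsf u^\pm$ the Lie algebras of $\mathsf H,\mathsf U^\pm$, non-resonance gives:
$$\Theta-1\text{ is invertible on }\mathsf u^\pm z^k\ (k\in\mathbb Z)\text{ and on }\mathsf h z^k\ (k\ne0). \tag{4.1}$$

Let $P,Q$ be tuples over a $\mathbb C$-algebra $R$, and set
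$$P_{(i,p)}=P_i(zq^p),\qquad Q_{(i,p)}=\zeta_i^{-p}Q_i(zq^p). \tag{4.2}$$
By (4.1) and induction on the height of roots, there is a unique frame over $R[[z]]$ with these data such that $n_{t+2}=\Theta(n_t)$. We call it the *periodic frame*. It satisfies $\mathbf Q_{(i,p+2)}(z)=\zeta^{-2}\varrho\,\mathbf Q_{(i,p)}(q^2z)$. Another choice of $\zeta$ multiplies it by a constant element of $\mathsf H$.

**Definition 4.1.** Let $P$ be polynomial. We call $Q$ a *solution* of the full $Q\widetilde Q$-system for $P$ if all vectors $\mathbf Q_\kappa(z)$ of the periodic frame are polynomial. A solution over $\mathbb C$ is *primitive* if these vectors vanish at no $z\in\mathbb C$. We denote by $\mathrm{QQ}_{\mathbf n}(P)$ the scheme of solutions in which $Q_i$ has degree $n_i$ and invertible leading coefficient.

For such a solution over any $R$, the equation for $n_t$ can also be solved in $R((z^{-1}))$. By (4.1), this bounds the degrees of the $\mathbf Q_\kappa$ in terms of $\mathbf n$ and $\deg P$. So polynomiality is a closed condition.

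The relation following (3.3) becomes the usual $Q\widetilde Q$-system:
$$Z^{\alpha_i/2}Q_i(zq_i^{-1})\widetilde Q_i(zq_i)-Z^{-\alpha_i/2}Q_i(zq_i)\widetilde Q_i(zq_i^{-1})=P_i(z)E_i[Q](z).$$
Equation (3.4) gives the *Bethe equations*:
$$Q_i(z)\ \text{ divides }\ Q_i(zq_i^2)\,(P_iE_i[Q])(zq_i^{-1})+Z^{\alpha_i}Q_i(zq_i^{-2})\,(P_iE_i[Q])(zq_i). \tag{4.3}$$

**Lemma 4.2.** *Every solution $Q$ for $P$ over $\mathbb C$ factors uniquely as $Q=GQ'$, where $P'=P/\Lambda[G]$ is polynomial and $Q'$ is a primitive solution for $P'$. Moreover $f^PQ=f^{P'}Q'$. In particular, all solutions are primitive if $P$ is minimal.*

*Proof.* The greatest common divisor of the coordinates of $\mathbf Q_{(i,p)}$ has the form $G_i(zq^p)$ with $G_i(0)=1$. By (F2), dividing by it gives the periodic frame of $(P',Q')$, whose vectors vanish nowhere.

Fix $z_0\in\mathbb C$. After a general constant translation, all top coordinates are nonzero at $z_0$. By Lemma 3.2 and (F3), the translated frame is regular at $z_0$, and hence so are its sources. ∎

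### 4.2. Baxter operators

For a tuple $F$, let $\chi_q(W)[F]$ be the result of the substitution
$$Y_{i,a}\mapsto Z^{\varpi_i}F_i(azq_i^{-1})/F_i(azq_i).$$
For $F_i=1+\varepsilon c_iz^k$ with $\varepsilon^2=0$, the coefficients of $\varepsilon z^k$ in the fundamental $q$-characters depend linearly on $(c_i)$. Let $J_k(Z)$ be the matrix of this linear map.

**Lemma 4.3.** *$J_k(Z)$ is invertible for every integer $k\ne0$.*

*Proof.* Let $c$ lie in the kernel. Over $\mathbb C[z^{\pm1}][\varepsilon]$, form the periodic frames with sources $1$ for $Q=1$ and for $Q=F$. By Corollary 3.5 they differ by a unique $g=1+\varepsilon\xi$. Uniqueness gives $\Theta(\xi)=\xi$, so $\xi$ is a constant element of $\mathsf h$ by (4.1). Comparing top coordinates gives $c=0$. ∎

Solving degree by degree and using (Q1), we obtain a unique tuple $\mathsf Q$ with coefficients in the Bethe algebra of $L(P)_{\mathbf n}$ such that
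$$T_W(z)=\chi_q(W)[f\mathsf Q]\qquad\text{for all }W. \tag{4.4}$$
Its coefficients generate the Bethe algebra. They are rational in $Z$ and regular at every non-resonant twist. The same construction applies to a tensor product of simple modules, with $P$ the product of their tuples.

**Definition 4.4.** The $\mathsf Q_i(z)$ are the *Baxter operators*.

The normalized transfer matrices of the dual prefundamental modules satisfy (4.4) by [FH15, §5]. By uniqueness, they are the expansions of the $\mathsf Q_i$ in the twist. We do not use this identification below.

### 4.3. Eigenvalues are solutions

**Theorem 4.5.** *Every joint eigenvalue $Q$ of $\mathsf Q$ on $L(P)_{\mathbf n}$ lies in $\mathrm{QQ}_{\mathbf n}(P)$, and $\deg\mathbf Q_\kappa\le D$.*

*Proof.* Rescaling the periodic frame by $f$ makes its sources equal to $1$. So Proposition 3.3, (4.4) and Lemma 2.1 give
$$\langle\mathbf Q_{\kappa_k}(z),\mathbf Q_\kappa(z)\rangle\text{ is a polynomial of degree }\le D\quad(k\ge0). \tag{4.5}$$

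*Step 1: very general twists.* Let $\mathsf H_0$ be the torus of all elements $\zeta$. It contains the sum of the positive coroots, which is a regular cocharacter. We impose two conditions:

- $q$ and the $\zeta_i$ are multiplicatively independent;
- all extremal coordinates of all $\mathbf Q_\kappa(0)$ are nonzero.

The second condition holds for generic $\zeta$. Indeed, at $z=0$ we have $X_{(i,p)}=\alpha_\imath(\zeta)^p$. If all $\alpha_\imath(\zeta)>1$, then $n_t(0)$ is the convergent product $\prod_{s<t}\exp(X_s\mathsf f_{\imath(s)})$. This product is totally positive, so its extremal coordinates are nonzero [Lu].

Fix $\kappa$ of color $\jmath$. Write $\mathbf Q_{\kappa_0}=\sum\mathbf c_{\eta,a}z^a$, where $\mathbf c_{\eta,a}$ has $\mathsf H_0$-weight $\eta$. For $k\ge0$, the vectors $\zeta^{2rk}\mathbf Q_{\kappa_0}(q^{-2rk}z)$ occur in (4.5). The sequences $k\mapsto(\eta(\zeta)q^{-a})^{2rk}$ are linearly independent. Hence each $\langle\mathbf c_{\eta,0},\mathbf Q_\kappa(z)\rangle$ is a polynomial of degree $\le D$. Taking $\eta$ lowest shows that $Q$ is polynomial.

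The linear forms $\langle\mathbf c_{\eta,0},\cdot\,\rangle$ have no common zero on the projective variety $\mathsf G\cdot[v_\jmath]$. Otherwise their zero locus would contain an $\mathsf H_0$-fixed point. Such a point is an extremal line, and this is excluded by the second condition.

So the coordinate ring of the cone $\overline{\mathsf Gv_\jmath}$ is finite over the subring generated by these forms. Each coordinate $x$ of $\mathbf Q_\kappa$ therefore satisfies an equation
$$x^m+a_1x^{m-1}+\dots+a_m=0,\qquad a_k\in\mathbb C[z],\quad\deg a_k\le kD. \tag{4.6}$$

The matrices (3.2) are rational. Hence the entries of one $b_t$ generate a finite extension of $\mathbb C(z)$ inside $\mathbb C((z))$ which is stable under $z\mapsto q^2z$. Its branch locus is finite and stable under multiplication by $q^2$, so it lies in $\{0,\infty\}$. The extension is thus generated by a root of $z$, and it must be trivial. Now (4.6) shows that $x$ is a polynomial of degree $\le D$.

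*Step 2: all non-resonant twists.* As $\zeta$ varies, the transfer matrices generate a finite torsion-free $\mathbb C[\mathsf H_0]$-algebra. So the points considered in Step 1 are dense in its spectrum. The coefficients of $\mathbf Q_\kappa$ are regular at all points over non-resonant twists. Those of degree $>D$ therefore vanish there.

*Step 3: the degrees.* Let $t_j(z)$ be the transfer matrix of $W^j_{1,1}$, divided by the value at $[f]$ of the lowest monomial of this module. It is polynomial in the $Z^{\alpha_i}$. By Lemma 2.1 and its proof, it is rational in $z$, with a fixed denominator, and regular at $\infty$. By (4.4) and (Q2), its eigenvalue is
$$\frac{Q_j(z)}{Q_j(zq_j^{-2})}\,\bigl(1+\text{terms divisible by some }Z^{\alpha_i}\bigr). \tag{4.7}$$
Each term is a product of factors
$$Z^{\alpha_i}\,(P_i/\Lambda_i[Q])(azq_i)\big/(P_i/\Lambda_i[Q])(azq_i^{-1}).$$

Consider an irreducible component of the spectrum of the $t_j$ over the affine space with coordinates $Z^{\alpha_i}$. It maps onto that space. Let $e_j$ be the generic degree of $Q_j$ on the component. By (4.7), $t_j(\infty)$ is then a polynomial in the $Z^{\alpha_i}$ with constant term $q_j^{2e_j}$.

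At the origin, $t_j(z)$ equals $(\mathsf T_j/f_j)(z)\big/(\mathsf T_j/f_j)(zq_j^{-2})$. By (R3), its eigenvalues at $z=\infty$ are $q_j^{2n_j}$. Hence $e_j=n_j$.

Finally, we show that the leading coefficient $c_i$ of $Q_i$ does not vanish at a non-resonant twist. At the generic point, write $Q_i=c_iz^{n_i}Q_i^\infty(z^{-1})$ and expand (4.7) at $\infty$. The coefficients of $Q^\infty$ are obtained recursively from those of the $t_j$ by inverting the matrices $J_{-k}(Z')$, $k\geq1$. Here $(Z')^\alpha=Z^\alpha q^{2(\mu,\alpha)}$ with $\mu=\lambda-\sum n_i\alpha_i$, so $Z'$ is non-resonant when $Z$ is. By Lemma 4.3 these coefficients are regular at non-resonant twists. One of them is $1/c_i$. ∎

## 5. Completeness

### 5.1. Auxiliary tensor factors

Fix $P$, $\mathbf n$ and $Z$, and integers $N_i\ge2n_i$. Put $N=\sum N_i$. For $\beta=(\beta_{i,k})_{1\le k\le N_i}$, set
$$V(\beta)=L(P)\otimes\bigotimes_i\bigotimes_kV_i(\beta_{i,k}^{-1}),\qquad B_i(z)=\prod_k(1-\beta_{i,k}z),$$
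where $V_i$ is the fundamental module with highest monomial $Y_{i,1}$. For generic $\beta$, this module is $L(PB)$.

An auxiliary factor enters the transfer matrices through $\mathcal R_{W,V_i}(\beta_{i,k}z)$. So the coefficients of the Baxter operators on $V(\beta)_{\mathbf n}$ are polynomial in $\beta\in\mathbb C^N$. By (R1), their characteristic polynomials depend only on $B$. By Theorem 4.5 and density, every eigenvalue is a solution for $PB$ with $\deg Q_i\le n_i$, and the degrees of the $\mathbf Q_\kappa$ are uniformly bounded.

The form of $\mathcal R(0)$ in (R1) gives one more property.

**(T)** Set to zero the parameters of the last few auxiliary factors. Then the Baxter operators are block triangular for the weight grading of these factors. The diagonal blocks are copies of the Baxter operators of the remaining product, with the same $Z$. The block of the highest weight vectors is a quotient.

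Let $\mathcal S$ be the set of pairs $(Q,B)$ such that $Q$ is an eigenvalue on $V(\beta)_{\mathbf n}$. It is closed, finite over the space of $B$, and of pure dimension $N$.

Call $Q$ *admissible* if, for each $i$, the polynomial $Q_i$ has $n_i$ distinct roots and the three polynomials
$$Q_i(zq_i),\qquad Q_i(zq_i^{-1}),\qquad P_iE_i[Q]$$
are pairwise coprime. Let $\mathcal Y^\circ$ be the set of pairs $(Q,B)$ such that $Q$ is admissible and satisfies (4.3) with $PB$ in place of $P$. Let $\mathcal Y$ be its closure.

For fixed admissible $Q$, each root $x$ of $Q_i$ imposes one linear relation between $B_i(xq_i)$ and $B_i(xq_i^{-1})$, with nonzero coefficients. These $2n_i$ points are distinct and nonzero. Hence $\mathcal Y^\circ$ is an affine bundle over the set of admissible $Q$, and **$\mathcal Y$ is irreducible of dimension $N$**.

**Proposition 5.1.** *We have $\mathcal Y\subset\mathcal S$, and a general point of $\mathcal Y$ is an eigenvalue of algebraic multiplicity one.*

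*Proof.* We first construct one admissible eigenvalue of multiplicity one. Start with $Q=1$ on the highest weight line of $L(P)$, and add the auxiliary factors one at a time.

Suppose that $Q$ is such an eigenvalue, of degree $\mathbf m$, and that we add a factor $V_i$. Let $\mathbf m'$ be either $\mathbf m$, or $\mathbf m$ with $m_i$ increased by one. When the new parameter is $0$, (T) shows that $Q$ is an eigenvalue on the weight space $\mathbf m'$. It has multiplicity one. Indeed, the weights $\varpi_i$ and $\varpi_i-\alpha_i$ of $V_i$ have multiplicity one, and by Theorem 4.5 the other blocks have eigenvalues of other degrees.

For a small generic value of the parameter, $Q$ deforms to an eigenvalue of multiplicity one and degree exactly $\mathbf m'$. The old roots move slightly, and the new root, if there is one, is near $\infty$. So this eigenvalue is admissible.

Thus the admissible eigenvalues of multiplicity one form a nonempty open subset of $\mathcal S$. It has dimension $N$ and lies in $\mathcal Y^\circ$ by (4.3). Hence it is dense in $\mathcal Y$. ∎

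### 5.2. Deformations of primitive solutions

Let $Q^0$ be a primitive solution of degree $\mathbf n$. Choose a finite set $\Omega\subset\mathbb C^\times$ of points distinct modulo $q^{2\mathbb Z}$, and a *window* of cuts $-t_0\le t\le t_0$. We require that every root of each $Q^0_i$ be of the form $z_0q^p$, where $z_0\in\Omega$ and $(i,p)$ is a chamber with $|p|<t_0-3r$. Note that $(z_0,(i,p))\mapsto(i,z_0q^p)$ is injective, both for chambers and for vertices.

**Lemma 5.2.** *If $Q^0$ is a primitive solution for $PB^0$, with $\deg B^0_i\le N_i$, then $(Q^0,B^0)\in\mathcal Y$.*

*Proof.* For $g\in\mathsf G$, let $Q^g_\kappa(z)$ be the top coordinate of $g\mathbf Q_\kappa(z)$. We claim that the following holds throughout the window for general $g$: the $Q^g_\kappa$ have simple zeros, and $Q^g_{s^-}$, $Q^g_{s^+}$, $P_sE_s[Q^g]$ are pairwise coprime.

Since $\mathbf Q_\kappa$ vanishes nowhere, it defines a map from $\mathbb C$ to a flag variety. So the zeros are simple by Kleiman's theorem [Kl].

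For fixed $z$, the equation $Q^g_\kappa(z)=0$ defines an irreducible divisor in $\mathsf G$. This divisor determines the color of $\kappa$ and the line of $\mathbf Q_\kappa(z)$. By (3.2), the vectors $\mathbf Q_{s^\pm}(z)$ are proportional for only finitely many $z$. Hence a common zero at $z$ imposes codimension two on $g$, except at finitely many $z$, where it imposes codimension at least one. The claim follows.

Let $g\to1$ through general elements, and fix small disjoint discs about the points of $\Omega$. Define
$$Q^{(g)}_i(z)=\prod\bigl(1-z/(xq^p)\bigr),$$
where $(i,p)$ runs over the chambers of the window and $x$ over the zeros of $Q^g_{(i,p)}$ in the discs. Then $Q^{(g)}$ is admissible and tends to $Q^0$. In the notation (4.2), we have $Q^g_\kappa=c_\kappa Q^{(g)}_\kappa$ on the discs, with holomorphic units $c_\kappa\to1$.

By Lemma 3.2, (F2) and (3.4), $Q^{(g)}$ satisfies the Bethe equations with the local sources $P_sB^0_s/\Lambda_s[c]$. These equations involve only the values of the sources at the $2n_i$ zeros of $Q^{(g)}_i(zq_i)\,Q^{(g)}_i(zq_i^{-1})$.

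Interpolate the values of $B^0_s/\Lambda_s[c]$ at these points by $B^{(g)}_i=B^0_i+z\,y_i(z)$, with $\deg y_i<2n_i$. Hermite's integral formula shows that $y_i\to0$. Thus the points $(Q^{(g)},B^{(g)})\in\mathcal Y^\circ$ tend to $(Q^0,B^0)$. ∎

Now take $B^0=1$. Let $R$ be a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$. Let $(Q,B)$ be a lift of $(Q^0,1)$ to $R$, with $\deg Q_i\le n_i$ and $\deg B_i\le N_i$.

For $z_0\in\Omega$, consider the frame on the window over $R((z-z_0))$ given by (4.2) for $(PB,Q)$, with $n_{-t_0}=1$. We say that $(Q,B)\in\mathcal X(R)$ if all its vectors $\mathbf Q_\kappa$ are defined over $R[[z-z_0]]$, for every $z_0\in\Omega$.

By (F3), it is equivalent to ask this of some frame with the same data. The condition defines a closed formal subscheme $\mathcal X$. It contains every lift which is a solution, and by (3.4) the Bethe equations hold on it.

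**Lemma 5.3.** *If the $N_i$ are large enough, then $\mathcal X$ is formally smooth.*

*Proof.* Let $R'\to R$ be a surjection whose kernel $\mathfrak a$ is killed by the maximal ideal. Let $(Q,B)\in\mathcal X(R)$, and lift $B$ arbitrarily to $B'$.

Fix $z_0\in\Omega$. Since $Q^0$ is primitive, there is $g\in\mathsf G(\mathbb C)$ such that the top coordinates of all $g\mathbf Q_\kappa$ are units of $R[[z-z_0]]$. By Lemma 3.2 and (F3), these vectors come from a frame over $R[[z-z_0]]$. By (F1), that frame lifts to a frame over $R'[[z-z_0]]$ with sources $PB'$.

Translate back by $g^{-1}$. We get a frame over $R'((z-z_0))$ with regular vectors, which lifts the original one.

Apply Weierstrass preparation to its top coordinates, for all $z_0\in\Omega$. The distinguished factors assemble into a tuple $Q'$ of degree $\mathbf n$ lifting $Q$. The top coordinates are then $c_\kappa Q'_\kappa$, with $c_\kappa\equiv1\pmod{\mathfrak a}$. By (F2), the frame with top coordinates $Q'_\kappa$ and sources $P_sB'_s/\Lambda_s[c]$ has regular vectors.

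Suppose that we change these sources by elements of $\mathfrak a\,(z-z_0)^M$. As $\mathfrak a$ is killed by the maximal ideal, the vectors change linearly, with coefficients depending only on $Q^0$, $P$ and the window. So regularity persists for some $M$ which is independent of $R'$ and of the $N_i$.

If the $N_i$ are large, Hermite interpolation gives a tuple $B''\equiv B'\pmod{\mathfrak a}$ with
$$B''_s\equiv B'_s/\Lambda_s[c]\pmod{\mathfrak a\,(z-z_0)^M}$$
for all $z_0\in\Omega$ and all $s$ in the window. Then $(Q',B'')\in\mathcal X(R')$ lifts $(Q,B)$. ∎

### 5.3. The spectrum of the Baxter operators

We can now prove the converse of Theorem 4.5.

**Theorem 5.4.** *Let $Q^0\in\mathrm{QQ}_{\mathbf n}(P)$ be primitive. Then the local ring $\mathcal O$ of $\mathrm{QQ}_{\mathbf n}(P)$ at $Q^0$ is an Artinian complete intersection. The generalized eigenspace of $Q^0$ in $L(P)_{\mathbf n}$ is a free $\mathcal O$-module of rank one, and the eigenspace is a line.*

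*Proof.* Take the $N_i$ as in Lemma 5.3.

*Step 1: comparison of the formal schemes.* By Lemma 5.2, $(Q^0,1)\in\mathcal Y$. Give $\mathcal Y$ and $\mathcal S$ their reduced structures. Their completions at this point satisfy
$$\widehat{\mathcal Y}\subset\widehat{\mathcal S}\subset\{\text{lifts which are solutions for }PB\}\subset\mathcal X .$$

The ring $\mathcal A$ of $\mathcal X$ is a regular local domain. Admissibility is the non-vanishing of one function. This function is nonzero on $\widehat{\mathcal Y}$, hence nonzero in $\mathcal A$. The Bethe equations hold in $\mathcal A$, so the generic point of $\operatorname{Spec}\mathcal A$ lies in $\mathcal Y^\circ$. Therefore all the inclusions are equalities.

In particular $\mathcal A$ has dimension $N$ and is finite over $\mathbb C[[B]]$, the ring of power series in the coefficients of the $B_i-1$. These coefficients form a system of parameters, and the quotient by them is $\mathcal O$. So $\mathcal O$ is an Artinian complete intersection.

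*Step 2: descent from $\beta$ to $B$.* By Hensel's lemma, $V(\beta)_{\mathbf n}\otimes\mathbb C[[\beta]]$ decomposes according to the eigenvalues at $\beta=0$. Let $\mathcal M$ be the summand for the eigenvalues of degree exactly $\mathbf n$.

Take the component along the highest weight vectors of all auxiliary factors. By (T) and Theorem 4.5, this gives an isomorphism $\mathcal M\to L(P)_{\mathbf n}[[\beta]]$, which intertwines the Baxter operators at $\beta=0$. We transport the operators along it.

The normalized $R$-matrix exchanging two neighbouring factors $V_i$ is an intertwiner over the fraction field, and it preserves the component just taken. It also respects $\mathcal M$, because the characteristic polynomials and their Hensel factorizations are symmetric in $\beta$. So the transported operators are symmetric in $\beta$, and they act on $L(P)_{\mathbf n}[[B]]$.

Let $\mathcal N$ be the summand for $Q^0$. It is free over $\mathbb C[[B]]$, and its support is $\widehat{\mathcal S}=\mathcal X$. Its fibre at $B=1$ is the generalized eigenspace of $Q^0$.

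*Step 3: freeness.* By Proposition 5.1, $\mathcal N$ has length one at the generic point of its support. So the ideal of $\mathcal X$, and the coefficients of $\mathsf Q_i$ of degree $>n_i$, kill $\mathcal N$ generically. Since $\mathcal N$ is torsion-free, they kill $\mathcal N$.

Thus $\mathcal N$ is a maximal Cohen–Macaulay module of rank one over the regular ring $\mathcal A$. It is therefore free, and its fibre at $B=1$ is $\mathcal O$. The eigenspace is the socle of $\mathcal O$, which is a line because $\mathcal O$ is Gorenstein. ∎

**Corollary 5.5.**

*(a) The map $Q\mapsto(\chi_q(W)[f^PQ])_W$ is a bijection from the points of $\mathrm{QQ}_{\mathbf n}(P)$ to the joint eigenvalues of the transfer matrices on the subspace of weight $\lambda-\sum n_i\alpha_i$ in $\bigoplus_{P'\preceq P}L(P')$.*

*(b) If $P$ is minimal, then the Bethe algebra of $L(P)_{\mathbf n}$ is isomorphic to $\mathbb C[\mathrm{QQ}_{\mathbf n}(P)]$, and $L(P)_{\mathbf n}$ is its regular representation. The eigenlines are in bijection with the solutions.*

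*(c) If $\deg P_i\ge2n_i$ for all $i$ and $P$ is generic, then (4.3) has exactly $\dim L(P)_{\mathbf n}$ admissible solutions. They are the eigenvalues of the Baxter operators, each with multiplicity one.*

*Proof.* Parts (a) and (b) follow from Theorems 4.5 and 5.4 and Lemma 4.2. Injectivity in (a) follows from Lemma 4.3.

For (c), apply Section 5.1 with the trivial module in place of $L(P)$ and with $N_i=\deg P_i$, so that $B$ plays the role of $P$. A very general $B$ is minimal, so all its eigenvalues are primitive. By Lemma 5.2, $\mathcal S=\mathcal Y$. A general fibre lies in $\mathcal Y^\circ$, and on it $B_i$ is prime to $Q_i(zq_i^{\pm1})$. Proposition 5.1 completes the proof. ∎

### 5.4. Twisted types

Let $\mathfrak g$ be simply-laced, $\sigma$ a diagram automorphism of order $m>1$, and $\omega$ a primitive $m$-th root of unity. We use the conventions of [H10] for $U_q(\mathscr L\mathfrak g^\sigma)$.

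Call a tuple *symmetric* if $F_{\sigma(i)}(\omega z)=F_i(z)$ for all $i$. The simple modules $L(P)$ are indexed by symmetric tuples of polynomials. Let $Z$ be $\sigma$-invariant and non-resonant for $\mathfrak g$. We now write $\mathrm{QQ}_{\mathbf n}(P)$ for the subscheme of symmetric solutions of the system for $\mathfrak g$. The space $L(P)_{\mathbf n}$ has weight $\lambda-\sum_{\bar i}(n_i/m_i)\alpha_{\bar i}$, where $\bar i$ runs over the orbits and $m_i$ is the order of the stabilizer of $i$.

We need two inputs.

- By [H10, Theorem 4.15], the identification $Y_{i,a}=Y_{\sigma(i),\omega a}$ induces a surjection of Grothendieck rings which preserves Kirillov–Reshetikhin modules. So (Q2) remains valid.
- By [Da00, Ka], (R1)–(R3) hold with $\mathsf T$ a symmetric tuple. In (R3), the factor $(1-z/a)^{\delta_{ij}}$ becomes $\prod(1-\omega^kz/a)$, taken over the $k\in\mathbb Z/m$ with $\sigma^k(i)=j$. The commutation relation changes in the same way, with $1/a$ replaced by the shift $x^\pm_{j,l}\mapsto x^\pm_{j,l-1}$.

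**Theorem 5.6.** *Theorems 4.5 and 5.4, and Corollary 5.5(a),(b), hold for $U_q(\mathscr L\mathfrak g^\sigma)$.*

*Proof.* Section 3 and Lemmas 4.2 and 4.3 are used for $\mathfrak g$ as they stand. The proof of Lemma 2.1 uses only (Q2) and (R1)–(R3), so it applies.

Compose the transfer matrices with the folding homomorphism, and define $\mathsf Q$ by (4.4). By uniqueness, $\mathsf Q$ is symmetric. So is the factor $G$ of a symmetric solution in Lemma 4.2. The other arguments need three changes.

First, in Theorem 4.5 we let $\zeta$ vary in the $\sigma$-fixed subtorus. This subtorus still contains the sum of the positive coroots, and it contains real points with all $\alpha_\imath(\zeta)>1$. These are the only properties of $\mathsf H_0$ that were used. The independence condition is imposed on $q$ and on one $\zeta_i$ from each orbit.

Second, in Section 5.1 we take auxiliary factors for one $i$ in each orbit, with $B_i=\prod_k(1-(\beta_{i,k}z)^{m_i})$, and we keep $Q$ and $B$ symmetric. The group $\langle\sigma\rangle$ acts freely on $I\times\mathbb C^\times$ by $(i,x)\mapsto(\sigma(i),\omega x)$. The Bethe equations impose one linear relation for each orbit of roots, and distinct orbits involve disjoint orbits of evaluation points. So $\mathcal Y$ is again irreducible, of the same dimension as the space of $B$.

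In Proposition 5.1, a new factor now adds one orbit of roots near $\infty$. Admissibility is preserved because their ratios are roots of unity and $q$ has infinite order. In Theorem 5.4, invariance under multiplying $\beta_{i,k}$ by an $m_i$-th root of unity follows from the isomorphism of the corresponding fundamental modules, normalized on the highest weight vector.

Third, in Section 5.2 the set $I\times\mathbb C^\times$ is partitioned into the blocks $\{(i,z_0q^p):(i,p)\text{ a chamber}\}$. The group $\langle\sigma\rangle$ permutes these blocks freely, again because $q$ has infinite order. The same holds for vertices. We choose $\Omega$ with one block from each orbit that meets the roots of $Q^0$, and we define the deformed $Q$ and $B$ on the other blocks by symmetry. The interpolation conditions then lie in distinct free orbits, so they can be met by symmetric tuples. The Bethe equations on the other blocks follow by symmetry. Lemmas 5.2 and 5.3, and with them Theorem 5.4, now follow by the same steps. ∎

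### 5.5. Further discussion

Two questions are not settled here. First, when $P$ is not minimal, a non-primitive solution always occurs on the module $L(P')$ given by Lemma 4.2, but we do not determine when it also occurs on $L(P)$. Second, resonant twists, including the periodic chain, are excluded. There the periodic frame may fail to exist or to be unique.

The divisors $Z^\alpha=1$ already appear as the poles of the product formula for the characters of the prefundamental modules, which are also the characters of the rings $U_q^-(w_s)$ [J]. The explicit models of [JKP23, JKP25, J] may therefore be a useful setting in which to regularize the Baxter operators at resonant twists.
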